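\documentclass[11pt,a4paper]{article}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{remark}[lemma]{Remark}

\renewcommand{\Re}{\mathrm{Re}\,}
\renewcommand{\Im}{\mathrm{Im}\,}
\newcommand{\e}{\varepsilon}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\OM}{\mathcal{O}_M}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\AAA}{\mathcal{A}}
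\newcommand{\un}{\mathrm{u}}
\newcommand{\st}{\mathrm{s}}
\newcommand{\lh}{\lambda_{\mathrm{h}}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\wh}{\widehat}

\title{Arnold diffusion near $L_3$ in the Restricted Spatial Circular 3-Body Problem. Complex collisions and drift in inclination}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Restricted Spatial Circular 3-Body Problem is a three degrees of freedom Hamiltonian system. It depends on one parameter, the mass ratio $\mu$, and reduces to the Kepler problem when $\mu=0$.

We prove that it has Arnold diffusion along the $1:1$ mean motion resonance for every small $\mu>0$. We construct coorbital orbits which stay far from collisions and whose inclination drifts back and forth by an amount independent of $\mu$. Such a drift was predicted by Baldom\'a, Giralt and Guardia in their study of the Lagrange point $L_3$.

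The orbits shadow a transition chain of whiskered tori, whose whiskers split by an exponentially small amount. We follow the whiskers in complex time up to a pair of collisions with the small primary, and deduce that the splitting is at least $\ee^{-C/\sqrt\mu}$. We also prove that the gaps between the tori are at most $\ee^{-c/\mu^{3/4}}$. The proof uses no numerical computation.
\end{abstract}

\tableofcontents

\section{Introduction}

In \cite{Arn64}, Arnold constructed a nearly integrable Hamiltonian with orbits whose actions change by an amount independent of the size of the perturbation. He conjectured that the same mechanism operates in the 3-Body Problem. The simplest autonomous model where this can happen is the Restricted Spatial Circular 3-Body Problem (RSC3BP). A star of mass $1-\mu$ and a planet of mass $\mu$ move on circles, and they attract a massless body which moves in space.

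We use rotating coordinates centered at the star, with the planet at $q_P=(-1,0,0)$. The Hamiltonian is
\begin{equation}\label{def:H}
H=\frac{|p|^2}{2}-\frac1{|q|}-(q_1p_2-q_2p_1)+\mu H_1(q),\qquad
H_1=\frac1{|q|}-q_1-\frac1{|q-q_P|},
\end{equation}
with $q,p\in\mathbb R^3$. Up to a translation and a constant, its restriction to $q_3=p_3=0$ is the planar Hamiltonian of \cite{BGG22}. We denote by $a$, $e$ and $\iota$ the osculating semimajor axis, eccentricity and inclination. They are first integrals when $\mu=0$.

\subsection{Drift in inclination along the \texorpdfstring{$1:1$}{1:1} resonance}

At the coorbital resonance $a\approx1$, the mean longitude of the massless body behaves as a slow pendulum. Its saddle corresponds to the Lagrange point $L_3$. It has two separatrix loops, one around $L_4$ and one around $L_5$. For the planar problem, Baldom\'a, Giralt and Guardia \cite{BGG22,BGG23a} obtained an asymptotic formula for the distance between the invariant manifolds of $L_3$, which is exponentially small in $\sqrt\mu$.

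In \cite[Section 1.1]{BGG23a} they describe their work as a first step towards Arnold diffusion along this resonance. For the RSC3BP they predict orbits with a drift in inclination, for which there is numerical evidence \cite{TSS14}. We prove that such orbits exist.

\begin{theorem}\label{thm:main}
There exists $c_*>0$ with the following property. Fix $0<e_0<c_*$ and $\iota_0>0$. Then, there exist $\mu_0,C>0$ such that, for every $\mu\in(0,\mu_0)$ and every sequence $(n_j)\in\{4,5\}^{\mathbb N}$, the Hamiltonian \eqref{def:H} has an orbit in the level $H=-\frac12-\sqrt{1-e_0^2}$ which satisfies:
\begin{enumerate}
\item $\displaystyle\liminf_{t\to+\infty}\iota(t)<\iota_0$ and $\displaystyle\limsup_{t\to+\infty}\iota(t)>c_*e_0$.
\item For all $t\geq0$, one has $|a(t)-1|\leq C\sqrt\mu$ and $|q(t)-q_P|>\frac25$.
\item Its mean longitude makes infinitely many excursions along the separatrix loops, and the $j$-th one goes around $L_{n_j}$.
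\end{enumerate}
\end{theorem}

The drift is independent of $\mu$. No value of $\mu\in(0,\mu_0)$ is excluded and there is no second perturbative parameter.

\begin{remark}
The constant $c_*$ is small and we do not compute it. The orbits trade a fixed part of their eccentricity for inclination. We do not prove that they can trade all of it, that is, reach the vertical Lyapunov orbit. By Neishtadt's averaging theorem \cite{Nei84}, the drift needs a time at least $\ee^{c/\sqrt\mu}$. We give no upper bound for this time.
\end{remark}

\subsection{Arnold diffusion and exponentially small splitting}

The constant in the formula of \cite{BGG22,BGG23a} was proven to be nonzero, with computer assistance, in \cite{BCGG23}. This leads to chaotic motions in the planar problem, on energy levels exponentially close to that of $L_3$ \cite{BGG23b}. The levels in Theorem~\ref{thm:main} are at a distance of order one from that of $L_3$. From these works we only use the description of the unperturbed separatrix in \cite[Theorem 2.2]{BGG22}.

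The published constructions of diffusion in the RSC3BP that we know of concern the point $L_1$ and rely on numerical computations \cite{DGR16,DGR25,ADGR26}. For the planar elliptic problem, diffusion along mean motion resonances is obtained in \cite{FGKR16,GKMR26} under hypotheses checked numerically. There are computer assisted proofs for the elliptic and the full problems \cite{CG23,CG25}. In these works the mass ratio is fixed and one starts from a system which is already chaotic. Analytic proofs are available near parabolic motions \cite{DKRS19,GPS23}, and along secular resonances of the 4-Body Problem \cite{CFG22}.

Here the limit $\mu=0$ is the Kepler problem in the elliptic regime, which has no hyperbolicity. There are three time scales, as in \cite{GGM99}, with frequencies of order $1$, $\sqrt\mu$ and $\mu$. The splitting associated to the slowest angle has polynomial size, but it does not produce drift. The drift is due to the fastest angle, whose effect is exponentially small. To detect it we use Lazutkin's idea \cite{Laz84} of following the invariant manifolds up to the complex singularities of the separatrix. In contrast with \cite{BGG22}, our singularities are logarithmic, and their effect can be computed without a Stokes constant. However, two of them lie at the same height, and their first order contributions may cancel.

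\subsection{Strategy to prove Theorem \ref{thm:main}}

\begin{enumerate}[label=\Alph*.]
\item We reduce the flow to a four dimensional symplectic map close to the identity. Its first order is a pendulum which depends on two slow variables.
\item We analyze this pendulum. We check a twist condition and a Melnikov condition, and we locate the complex singularities of its separatrix.
\item We construct a normally hyperbolic annulus. We prove that its invariant circles have gaps of size $\OO(\ee^{-c/\mu^{3/4}})$, and that their whiskers are analytic up to errors of the same size.
\item We compute the effect on an orbit of a passage close to a complex collision.
\item We show that the effects of the two collisions cannot cancel identically, since the first one displaces the second. The two constants theorem turns this into a lower bound for the splitting on the real domain. This bound is much larger than the gaps, so one obtains a transition chain.
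\end{enumerate}

Section~\ref{sec:results} carries out Step A, states the results of the other steps and deduces Theorem~\ref{thm:main}. Sections \ref{sec:frozen}--\ref{sec:splitting} contain the proofs for Steps B--E.

\section{Main results}\label{sec:results}

\subsection{A singular perturbation formulation}

Let $\la$ be the mean longitude and $-\phi$ the longitude of the pericenter, both in the rotating frame, and let $g$ be the argument of the pericenter. Define
\[
L=\sqrt a,\qquad G=L\sqrt{1-e^2},\qquad \Gamma=L-G\cos\iota,\qquad J=G(1-\cos\iota).
\]
Then $(\la,L)$, $(\phi,\Gamma)$ and $z=(g,J)$ are canonical pairs for $e,\iota>0$, and
\[
H=-\tfrac32+f(L)+\Gamma+\mu H_1,\qquad f(L)=\frac32-L-\frac1{2L^2}=-\frac32(L-1)^2+\OO(L-1)^3 .
\]
The level in Theorem~\ref{thm:main} is $H=-\frac32+\Gamma_0$, with $\Gamma_0=1-\sqrt{1-e_0^2}$. On it we write $\Gamma=\Gamma_0-K$, where
\begin{equation}\label{def:K}
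K=f(L)+\mu H_1\big|_{\Gamma=\Gamma_0-K}.
\end{equation}
If $\phi$ is taken as time, $K$ is the Hamiltonian for $(\la,L,z)$. We denote by $\PP$ its flow map from $\phi=-\pi$ to $\phi=\pi$. We also define
\begin{equation}\label{def:W}
W(\la,L,z)=\frac1{2\pi}\int_{-\pi}^{\pi}H_1\big(\la+f'(L)\phi,L,\phi,\Gamma_0-f(L),z\big)\,d\phi,\qquad V=W|_{L=1}.
\end{equation}
We write $D$ for the function $(q_1+1)^2+q_2^2+q_3^2$ evaluated at the same arguments.

Let us introduce
\[
\e=\sqrt\mu,\qquad h=2\pi\e,\qquad L=1+\e\La,\qquad \nabla^\perp=(\partial_J,-\partial_g).
\]
The map $\PP$ is exact symplectic for $\Omega=d\la\wedge d\La+\e^{-1}dg\wedge dJ$. Away from collisions it is analytic in $(\la,\La,z,\e)$ and has the form
\begin{equation}\label{eq:P}
\bar\la=\la-3h\La+\OO(h^2),\quad
\bar\La=\La-h\partial_\la V+\OO(h^2),\quad
\bar z=z+h\e\nabla^\perp V+\OO(h^3).
\end{equation}
We continue $V$ to complex values by deforming the path in \eqref{def:W} so that it avoids the zeros of $D$. The points reached in this way are called \emph{regular}. Near a regular point, the same path defines the analytic continuation of $\PP$, and \eqref{eq:P} remains valid.

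\subsection{The frozen system and its separatrix}

The \emph{frozen system} is given by the Hamiltonian
\[
H_{\mathrm p}=-\tfrac32\La^2+V(\la,z),
\]
where $z$ is a parameter. We call its time $u$. As $e_0\to0$, $V$ tends to the potential of \cite{BGG22},
\[
V_0(\la)=1-\cos\la-\frac1{2\cos(\la/2)}.
\]
Thus, for small $e_0$, there is a saddle $(\la_{\st}(z),0)$ close to the origin, with two homoclinic loops. We denote its energy by $k(z)=V(\la_\st(z),z)$.

We work with the loop $\la>\la_\st$, which surrounds $L_5$. We denote by $\AAA(z)$ the area it encloses and by $\lh(u)$ its time parametrization, with $u=0$ at the turning point. The other loop is its mirror image under the reversing symmetry $(\la,\phi,g)\mapsto-(\la,\phi,g)$. All the statements and proofs below apply to it after reversing the signs of $\la$ and $\La$.

We set $\sigma=\sqrt{J/\Gamma_0}$, so that $\iota=e_0\sigma(1+\OO(e_0^2))$ at $L=1$.

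\begin{proposition}\label{prop:real}
There exists $c_0>0$ such that, for $e_0$ small enough, the following holds in $\{0<\sigma\leq\frac12\}$.
\begin{enumerate}
\item One has $\partial_Jk<0$. The level curves of $k$ are graphs $J=Y(g)$ with $Y(g)/Y(0)=1+\OO(e_0^2)$. As a function of the action $I=\frac1{2\pi}\oint J\,dg$, $k$ satisfies $k''(I)<0$.
\item On each level curve, $S(g)=-\AAA(g,Y(g))$ has a critical point $g_0$, depending continuously on the curve, such that $S''(g_0)>0$ and $|\cos g_0|\geq c_0$.
\end{enumerate}
\end{proposition}

\begin{theorem}\label{thm:sing}
There exist $e_*>0$ and $\sigma_*\in(0,\frac12)$ with the following property. Let $0<e_0<e_*$ and let $z$ be real, with $0<\sigma\leq\sigma_*$ and $|\cos g|\geq c_0$. Then there exist $T_+$ and $T_-=-\overline{T_+}$, with $\Re T_+>0$ and $A:=\Im T_\pm>0$, such that:
\begin{enumerate}
\item $\lh$ extends continuously to the strip $|\Im u|\leq A$. At all points other than $T_\pm$ and $\overline{T_\pm}$, it is analytic and $\lh(u)$ is regular.
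\item There are analytic functions $\la_\pm(L,z)$ with $\la_\pm(1,z)=\lh(T_\pm)$ such that, for small $\xi=\la_\pm(L,z)-\la$ in the sector $|\arg\xi|\leq\frac{3\pi}4$,
\[
W=\fa\log\xi+\fr .
\]
The functions $\fa,\fr$ are analytic in $(\xi,L,z)$ at $\xi=0$, and $\fa\neq0$, $|\arg\fa|\leq\frac\pi8$. The path in \eqref{def:W} can be chosen so that
\begin{equation}\label{eq:path}
|D|\geq c|\xi|,\qquad \int|D|^{-m}|d\phi|\leq C|\xi|^{\frac12-m}\quad\text{for } 1\leq m\leq3 .
\end{equation}
For $u$ in the strip and close to $T_\pm$, the separatrix lies in this sector and $|\arg\frac{d\xi}{du}-\frac\pi2|\leq\frac\pi{16}$.
\item Let $T_\pm(E,z)$ be the time that the frozen solution with energy $E$ takes from its turning point to $\la_\pm(1,z)$. These functions are analytic close to $(k(z),z)$. For real arguments, $T_-=-\overline{T_+}$ and
\[
\partial_E(T_+-T_-)<0 .
\]
\end{enumerate}
\end{theorem}

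\subsection{The invariant circles and their whiskers}\label{sec:circlesStatement}

From now on we fix $e_0$ and a compact annulus $\ZZ\subset\{0<\sigma<\sigma_*\}$ bounded by two level curves of $k$. The constructions start on a slightly larger annulus, which we shrink finitely many times without mention. The letters $C,c$ denote positive constants independent of $\e$, and $\e$ is always small enough.

We use two kinds of small errors.
\begin{itemize}
\item A quantity is \emph{negligible} if it is $\OO(\exp(-c\,\e^{-3/2}))$ for some $c>0$.
\item We fix a large integer $M$, and write $\OM$ for a quantity which is $\OO(\e^{m})$, where $m\to\infty$ as $M\to\infty$. Only finitely many conditions are imposed on $M$.
\end{itemize}

\begin{proposition}\label{prop:circles}
The map $\PP$ has a locally invariant normally hyperbolic annulus $\MM$, which is a graph over $\ZZ$ and is $\OO(\e)$-close in $C^M$ to the annulus of saddles. Let $F=\PP|_\MM$.
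\begin{enumerate}
\item There is a function $\KK$ on $\MM$, with $\KK=k+\OO(\e)$ in $C^1$. In suitable action-angle coordinates $(\theta,B)$, $\KK$ depends only on $B$ and, up to negligible errors, the area form is $d\theta\wedge dB$ and
\[
F(\theta,B)=(\theta+h\e\KK'(B),B).
\]
Moreover $\KK'=k'+\OO(\e)$ and $\KK''=k''+\OO(\sqrt\e)$.
\item There is a family $\mathfrak C$ of invariant circles on which $F$ is minimal. On each $\CC\in\mathfrak C$, $\KK$ differs negligibly from a constant $\KK_\CC$, and $\CC$ is $\OO(\e)$-close in $C^M$ to $\{k=\KK_\CC\}$. Every point of $k(\ZZ)$ is at a negligible distance from some $\KK_\CC$.
\end{enumerate}
\end{proposition}

We denote by $\pi^\un$ and $\pi^\st$ the projections of $W^{\un}(\MM)$ and $W^\st(\MM)$ onto $\MM$ along the unstable and stable fibers.

\paragraph{Flow box coordinates.}
By \eqref{eq:P} and the formal interpolation of maps close to the identity (see \cite{BG94}), there is a Hamiltonian $\wh H=H_{\mathrm p}+\OO(\e)$, polynomial in $\e$, whose time $h$ map with respect to $\Omega$ is $\PP+\OM$. It continues analytically along with $\PP$.

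Fix $\CC\in\mathfrak C$. Let $J=Y(g)$ be the curve $\{k=\KK_\CC\}$ and $z_0=(g_0,Y(g_0))$. Let $E_0=k(z_0)+\OO(\e)$ be the value of $\wh H$ at some point of $\CC$. We assign the coordinates $(u,E,y)$ to the image, by the time $u$ flow of $\wh H$, of the point near the turning point with $\La=0$, $z=y$ and $\wh H=E$. Then,
\begin{equation}\label{eq:flowbox}
\Omega=du\wedge dE+\e^{-1}dy_1\wedge dy_2,\qquad \PP(u,E,y)=(u+h,E,y)+\OM,\qquad z=y+\OO(\e).
\end{equation}
To specify their domain, we fix a large $R$ and a small $\rho$, and take $T_\pm$ and $A$ at $z_0$. Let
\[
\DD^\un=\{|\Re u+R|\leq2,\ |\Im u|\leq A+1\},\qquad \DD^\st=-\DD^\un .
\]
Let $\DD$ be the union of the $1$-neighborhoods of $\DD^\un$ and $\DD^\st$ with the rectangle $\{|\Re u|\leq R,\ |\Im u|\leq A\}$, minus the discs of radius $\rho/2$ centered at the four singularities. By Theorem~\ref{thm:sing}, \eqref{eq:flowbox} holds for $u$ in a neighborhood of $\DD$ and $(E,y)$ in a small complex ball $\BB$ centered at $(k(z_0),z_0)$. Its radius is independent of $\e$. By the compactness of $\ZZ$, all constants below are uniform in $\CC$.

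\begin{proposition}\label{prop:whiskers}
Let $\diamond=\un,\st$.
\begin{enumerate}
\item In the real flow box, $W^\diamond(\CC)$ contains a graph over $(u,y_1)$ of the form $E=E_0+\OM$, $y_2=Y^\diamond(y_1)+\OM$. In the $C^6$ norm,
\[
Y^\diamond=Y+\OO(\e),\qquad Y^\un-Y^\st=\e S'+\OO(\e^2).
\]
In particular, $Y^\un-Y^\st$ has a zero $g_\e=g_0+\OO(\e)$.
\item Write $y_1=g_\e+\e s$. There are analytic functions $\wh E^\diamond(u,s)$, $\wh Y^\diamond(u,s)$ on $\DD^\diamond\times\{|s|\leq1\}$ which, for real arguments, differ negligibly from the functions defining these graphs. They satisfy
\[
\wh E^\diamond=E_0+\OO(\e^2),\qquad \wh Y^\un=Y^\un(g_\e)+\e Y'(g_0)s+\OO(\e^2)
\]
and, if $\bar s-s=\OO(\e)$,
\begin{equation}\label{eq:diffY}
\wh Y^\un(u,s)-\wh Y^\st(\bar u,\bar s)=\e^2S''(g_0)s-\e Y'(g_0)(\bar s-s)+\OO(\e^3).
\end{equation}
\item $W^\un(\CC)\cap W^\st(\MM)$ contains a curve $X(u)$, $|u|\leq R+2$, which is locally invariant by $\PP$ and on which $y=z_0+\OO(\e)$. The stable fiber through $X(u)$ is transverse to $W^\un(\MM)$, and $\frac{d}{du}\pi^\st X(u)=\e\nabla^\perp k(z_0)+\OO(\e^2)$.
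\end{enumerate}
\end{proposition}

Here and below, a short bar marks a second point or an image, and a long bar denotes complex conjugation.

\subsection{The passage close to a complex collision}

Close to $T_\pm$, the flow of $\wh H$ no longer approximates $\PP$. The next theorem gives the resulting jump in the flow box coordinates.

\begin{theorem}\label{thm:passage}
Let $T=T_\pm(E,y)$ and $n=\lfloor2\rho/h\rfloor$. If $\rho$ and $\BB$ are small enough, there is an analytic function $b(E,y;\e)$ on $\frac12\BB$, with $C^{-1}\leq|b|\leq C$, such that the following holds. Assume that
\[
|\Re(u-T)+\rho|\leq \tfrac h2,\qquad \Im u\geq-\tfrac A2,\qquad |w|\leq\e,\quad\text{where } w=\ee^{-i(u-T)/\e}.
\]
Then $\PP^n$ continues analytically to $(u,E,y)$ and
\[
\PP^n(u,E,y)=(u+nh,E,y)+bw\,\Big(\partial_ET+\OO(\e),\ 1+\OO(\e),\ \e\nabla^\perp T+\OO(\e^2)\Big)+\OM .
\]
\end{theorem}

\subsection{The transition chain}

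\begin{theorem}\label{thm:chain}
There exists $C_1>0$ such that, if $\CC,\CC'\in\mathfrak C$ and $|\KK_\CC-\KK_{\CC'}|\leq\ee^{-C_1/\e}$, then $W^\un(\CC)\cap W^\st(\CC')$ contains a point close to each of the two loops. At these points the stable fiber is transverse to $W^\un(\MM)$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $c_*=\min\{e_*,\sigma_*/3\}$. Choose $\ZZ$ so that $\iota<\iota_0$ on its lower boundary and $\sigma>\sigma_*/2$ on the upper one. The gaps between the numbers $\KK_\CC$ are negligible, hence smaller than $\ee^{-C_1/\e}$. By Theorem~\ref{thm:chain}, there is a sequence of circles $\CC_j$ which travels infinitely many times between the two boundaries, and there are points $X_j\in W^\un(\CC_j)\cap W^\st(\CC_{j+1})$ close to the loop around $L_{n_j}$.

We apply Arnold's obstruction argument. By the inclination lemma for normally hyperbolic manifolds \cite[Theorem 2]{Sab15}, the following holds. If an arc crosses $W^\un(\MM)$ transversally at $X$, then its $m$-th preimage contains arcs which approach the stable fiber of $F^{-m}(\pi^\un X)$, on compact sets, as $m\to\infty$. We take as arc the stable fiber through $X_j$, which lies in $W^\st(\CC_{j+1})$. Since $\CC_j$ is minimal, its preimages accumulate on every point of $W^\st(\CC_j)$.

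Hence, every open set which meets $W^\st(\CC_j)$ contains a point of $W^\st(\CC_{j+1})$. The orbit of this point first approaches $\CC_j$ and then follows that of $X_j$ as closely as we wish. By induction we obtain nested compact balls, and a point in their intersection shadows the whole chain.

Along its orbit $\La$ is bounded, which gives the estimate for $a$. When $e_0=0$, the minimal distance from the loops to the planet is $\sqrt2-1>\frac25$. This gives Item 2 if $e_*$ is small.
\end{proof}

\section{Analysis of the frozen system}\label{sec:frozen}

\subsection{Proof of Proposition \ref{prop:real}}

Let $\ell=\la+\phi$ be the mean anomaly and $\upsilon$ the true anomaly. Set $Z=|q|\ee^{i(\upsilon-\ell)}$, $\varsigma=\sin^2\frac\iota2$ and $J_e=\Gamma_0-J$. At $L=1$ one has
\[
e^2=2J_e-J_e^2,\qquad \varsigma=\frac{J}{2(1-J_e)},
\]
\[
q_1=\Re(Z\ee^{i\la})+\varsigma\,\Re\big(Z\ee^{i(2\ell+2g-\la)}-Z\ee^{i\la}\big),\qquad D=1+|Z|^2+2q_1 .
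\]
We denote by $\av{\cdot}$ the average in $\ell$. Since $\av{|q|^{-1}}=1$,
\[
V=1-U,\qquad U=\av{q_1+D^{-1/2}} .
\]
The function $U$ is even in $e$. Therefore, away from $\la=\pm\pi$, it is analytic in $(\la,g,J_e,J)$ at $J_e=J=0$. It does not depend on $g$ when $J=0$. The classical expansion of the Kepler motion gives
\begin{multline}\label{eq:Z}
Z=1-\frac{e^2}2-\frac{e^4}{64}-\frac{3e}2\ee^{-i\ell}+\Big(\frac e2-\frac{3e^3}8\Big)\ee^{i\ell}\\
+\frac{e^2}8\big(3\ee^{2i\ell}+\ee^{-2i\ell}\big)+\frac{e^3}{24}\big(8\ee^{3i\ell}+\ee^{-3i\ell}\big)+\dots
\end{multline}
The omitted terms are $\OO(e^4)$, and their average is $\OO(e^6)$.

\paragraph{The dependence on $g$.}
At first order in $\varsigma$, the part of $U$ which depends on $g$ is
\[
\varsigma\,\Re\Big(\ee^{i(2g-\la)}\av{(1-|1+Z\ee^{i\la}|^{-3})Z\ee^{2i\ell}}\Big).
\]
To compute its leading term, of order $e^2$, we keep only the powers of $\epsilon=e\,\ee^{-i\ell}$. That is, we replace $Z-1$ by $Z_1=-\frac32\epsilon+\frac18\epsilon^2$ and $\overline Z-1$ by $Z_2=\frac12\epsilon+\frac38\epsilon^2$. Let $\mathsf t=\tan\frac\la2$ and $\mathsf d=2\cos\frac\la2$. Then $|1+Z\ee^{i\la}|^{-3}Z$ becomes
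\[
\mathsf d^{-3}\Big(1+\frac{1+i\mathsf t}2Z_1\Big)^{-\frac32}\Big(1+\frac{1-i\mathsf t}2Z_2\Big)^{-\frac32}(1+Z_1).
\]
Its coefficient of $\epsilon^2$ is $-\mathsf d^{-3}(\frac58+\frac{51}{32}\mathsf t^2+\frac3{16}i\mathsf t)$. Thus, the leading term of $U$ which depends on $g$ is $J_eJ\,\Re(\Upsilon(\la)\ee^{2ig})$, where
\[
\Upsilon(\la)=\ee^{-i\la}\Big(\frac18+\frac{20+51\mathsf t^2+6i\mathsf t}{32\,\mathsf d^3}\Big).
\]
In particular $\Upsilon(0)=\frac{13}{64}$. Since $2\mathsf t\cos\la=(1-\mathsf t^2)\sin\la$,
\begin{equation}\label{eq:ImUps}
\Im\Upsilon(\la)=-\sin\la\Big(\frac18+\frac{17+54\mathsf t^2}{32\,\mathsf d^3}\Big)<0\qquad\text{for }\la\in(0,\pi).
\end{equation}

\paragraph{The twist.}
Take $\la=0$ and write $Z=1+\alpha+i\beta$. Up to terms of order five,
\[
\frac1{|1+Z|}=\frac12-\frac\alpha4+\frac{2\alpha^2-\beta^2}{16}-\frac{2\alpha^3-3\alpha\beta^2}{32}+\frac{8\alpha^4-24\alpha^2\beta^2+3\beta^4}{256}.
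\]
By \eqref{eq:Z}, up to $\OO(e^6)$,
\begin{gather*}
\av\alpha=-\tfrac12e^2-\tfrac1{64}e^4,\qquad \av{\alpha^2}=\tfrac12e^2+\tfrac34e^4,\qquad \av{\beta^2}=2e^2-\tfrac{23}{32}e^4,\\
\av{\alpha^3}=-\tfrac38e^4,\quad\av{\alpha\beta^2}=-\tfrac74e^4,\quad\av{\alpha^4}=\tfrac38e^4,\quad\av{\alpha^2\beta^2}=\tfrac12e^4,\quad\av{\beta^4}=6e^4 .
\end{gather*}
Hence $U|_{\varsigma=0}=\frac32-\frac7{16}e^2+\frac{11}{512}e^4+\OO(e^6)$. The part of the coefficient of $\varsigma$ which does not depend on $g$ is
\[
-\av{(1-|1+Z|^{-3})(1+\alpha)}=-\av{1+\alpha}+\tfrac18\av{1-\tfrac12\alpha-\tfrac38\beta^2}+\OO(e^4)=-\tfrac78\big(1-\tfrac12e^2\big)+\OO(e^4).
\]
The coefficient of $\varsigma^2$ at $e=0$ is $\frac3{64}\av{(\cos(2\ell+2g)-1)^2}=\frac9{128}$. The part of $V$ which does not depend on $g$ is even in $\la$, so $\la_\st$ is of second order in $(J_e,J)$. We obtain
\[
k=-\frac12+\frac78J_e+\frac7{16}J-\frac{67}{128}J_e^2-\frac9{512}J^2-\frac{13}{64}J_eJ\cos2g+\OO(J_e,J)^3
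\]
(a normal form of this order at $L_3$ is also computed in \cite{CCP16}). Now substitute $J_e=\Gamma_0-J$. Then $\partial_Jk=-\frac7{16}+\OO(\Gamma_0)$, and the level curve with action $I$ is
\begin{equation}\label{eq:level}
Y(g)=I\big(1-\tfrac{13}{28}(\Gamma_0-I)\cos2g+\OO(\Gamma_0^2)\big).
\end{equation}
One step of averaging in $g$ gives
\[
k''(I)=-2\big(\tfrac{67}{128}+\tfrac9{512}\big)+\OO(\Gamma_0)=-\tfrac{277}{256}+\OO(\Gamma_0).
\]
This proves Item 1.

\paragraph{The Melnikov function.}
Differentiating $\AAA=2\int\sqrt{\frac23(V-k)}\,d\la$ with respect to any parameter, one gets
\begin{equation}\label{eq:gradA}
\partial\AAA=\int_{-\infty}^\infty\big(\partial V(\lh(u),z)-\partial k(z)\big)\,du .
\end{equation}
Let $\la_0(u)$ be the separatrix of $V_0$ and $\Upsilon_1=\int(\Upsilon(\la_0(u))-\Upsilon(0))du$. By \eqref{eq:ImUps}, $\Im\Upsilon_1<0$. By \eqref{eq:gradA}, the part of $\AAA$ which depends on $g$ is $-J_eJ(\Re(\Upsilon_1\ee^{2ig})+\OO(\Gamma_0))$. Restricting $\AAA$ to \eqref{eq:level} adds a real multiple of $\cos 2g$ of the same order. Therefore, in the $C^2$ norm,
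\[
S(g)=\text{const}+(\Gamma_0-I)I\,\big(\Re(\Upsilon_2\ee^{2ig})+\OO(\Gamma_0)\big),
\]
where $\Upsilon_2$ is an absolute constant with $\Im\Upsilon_2=\Im\Upsilon_1\neq0$. So $S$ has a nondegenerate minimum at $2g_0=\pi-\arg\Upsilon_2+\OO(\Gamma_0)$, and $\sin2g_0$ is bounded away from zero. \qed

\subsection{Proof of Theorem \ref{thm:sing}}

We use the following result \cite[Theorem 2.2]{BGG22}. The separatrix $\la_0(u)$ extends analytically to a strip $|\Im u|<A_0$. Its only singularities on the boundary are $\pm iA_0$, where $\pi-\la_0(u)$ behaves as a nonzero multiple of $(u\mp iA_0)^{2/3}$. By conservation of energy, $\cos(\la_0/2)\neq0$ at all other points of the closed strip. So the main task is to analyze a neighborhood of $\la=\pi$.

Let $x=\pi-\la$ and $\eta=x/e_0$. At $L=1$,
\begin{equation}\label{eq:Hill}
q-q_P=\big(e\cos\ell,\ x-2e\sin\ell,\ \iota\sin(\ell+g)\big)+\OO\big((|x|+e_0)^2\big),
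\end{equation}
and in this formula one can replace $\ell$ by $\pi+\phi$. For bounded $\eta$, the vector $(q-q_P)/e_0$ is analytic in $(\eta,\phi,g,e_0,\sigma)$ at $e_0=\sigma=0$. At these values of the parameters,
\begin{equation}\label{eq:D0}
e_0^{-2}D=(\eta-2\sin\ell)^2+\cos^2\ell .
\end{equation}
Below we fix small constants $\delta_0,\delta_1$ and a large one $K_0$, and then we take $e_*,\sigma_*$ small.

\paragraph{Step 1. The two collisions.}
For $\eta=2$, the only zero of \eqref{eq:D0} with $\phi\in[-\pi,\pi]$ is $\phi=-\frac\pi2$, which is a nondegenerate minimum. By the analytic Morse lemma, for $(\eta,e_0,\sigma)$ close to $(2,0,0)$ there is a local coordinate $\psi$, replacing $\phi$, such that
\[
e_0^{-2}D=\mathsf m+\psi^2,
\]
with $\mathsf m$ independent of $\psi$. At $\psi=0$, the vector $(q-q_P)/e_0$ is orthogonal to its derivative in $\phi$. Let $\mathsf b_1,\mathsf b_2$ be its components in an analytic orthonormal frame of the orthogonal plane, whose second vector is the normalized projection of $(0,0,1)$. Then $\mathsf m=\mathsf b_1^2+\mathsf b_2^2$. The symmetry $q_3\mapsto-q_3$ shows that $\mathsf b_2$ is odd in $\sigma$. By \eqref{eq:Hill},
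\[
\mathsf b_1=\eta-2+\OO(e_0+\sigma^2+|\eta-2|^2),\qquad \mathsf b_2=\sigma\big(\cos g+\OO(e_0+\sigma+|\eta-2|)\big).
\]
Therefore $\mathsf m$ equals $(\eta-\eta_+)(\eta-\eta_-)$ times a function close to $1$. Here $\eta_-=\overline{\eta_+}$, the points $\eta_\pm$ tend to $2$ as $e_0,\sigma\to0$, and $\Im\eta_+=\sigma|\cos g|(1+o(1))>0$.

Let $\QQ_0$ be the set of points of the box $\{|\Re\eta-2|\leq2\delta_1,\ |\Im\eta|\leq\delta_1\}$ such that $|\arg(\eta-\eta_\pm)|\leq\frac{3\pi}4$ for both signs. For $\eta\in\QQ_0$, we cross a fixed small disc around $\psi=0$ along the diameter of direction $\frac14\arg\mathsf m$, and we join it to the original path along the boundary of the disc. On this diameter $|\arg(\mathsf m/\psi^2)|\leq\frac{4\pi}5$, and so
\begin{equation}\label{eq:pathm}
|\mathsf m+\psi^2|\geq c(|\mathsf m|+|\psi|^2).
\end{equation}
If $\varphi$ is analytic, $\int\varphi(\psi)(\mathsf m+\psi^2)^{-1/2}d\psi$ has the form $\varphi_1(\mathsf m)\log\mathsf m+\varphi_2(\mathsf m)$, with $\varphi_1,\varphi_2$ analytic and $\varphi_1(0)=-\varphi(0)$. This follows by integrating the Taylor series of $\varphi$. Hence, on $\QQ_0$,
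\begin{equation}\label{eq:Vlog}
e_0V=\Big(\frac1{2\pi}+\OO(\delta_1)\Big)\log\big((\eta-\eta_+)(\eta-\eta_-)\big)+\OO(1),
\end{equation}
where both error terms are analytic in the box.

For fixed $e_0$, this construction extends analytically to $(L,z)$ close to their given values. Set $\la_\pm=\pi-e_0\eta_\pm$. Close to one of these points the logarithm centered at the other is analytic. Thus \eqref{eq:pathm} and \eqref{eq:Vlog} give the claims on $W$ and $D$ in Item 2.

Let $E=k(z)$ and $\NN=\sqrt{6(E-V)}$. If $\delta_1$ is small, \eqref{eq:Vlog} implies
\begin{equation}\label{eq:argN}
|\arg\NN|\leq\tfrac\pi{16}\qquad\text{on }\QQ_0 .
\end{equation}

\paragraph{Step 2. A sign property.}
Let $\QQ_1$ be the set $\{\Re\eta\geq2,\ |x|\leq\delta_0\}$ minus the interior of the box. We claim that, on $\QQ_1$, $D\neq0$ for real $\phi$ and
\begin{equation}\label{eq:sign}
\Im U<0\ \text{ if }\Im x>0,\qquad E-V>0\ \text{ if }\Im x=0,\qquad |E-V|\geq c/|x| .
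\end{equation}

Assume first that $|\eta|\geq K_0$. By \eqref{eq:Hill}, $D=x^2(1+\OO(K_0^{-1}+\delta_0))$ in the annulus $\frac12K_0e_0\leq|x|\leq2\delta_0$. So $U-1/x$ is analytic there, real for real $x$, and of size $\OO(K_0^{-1}+\delta_0)/|x|$. By Cauchy estimates,
\[
\Im U=-\frac{\Im x}{|x|^2}\big(1+\OO(K_0^{-1}+\delta_0)\big),
\]
and the claim follows.

Assume now that $|\eta|\leq K_0$, and take first $e_0=\sigma=0$. The expression \eqref{eq:D0} is the product of the two numbers $\eta-2\sin\ell\pm i\cos\ell$. For $\Re\eta\geq2$ and $\eta\neq2$, they are nonzero and have nonnegative real part. The imaginary part of the product is $2(\Re\eta-2\sin\ell)\Im\eta$. Hence $U_0=\lim e_0U$ satisfies $\Re U_0>0$, and $\Im U_0<0$ when $\Im\eta>0$. Moreover $U_0'<0$ on the real line. These strict inequalities persist on a compact set for small $e_0,\sigma$, which proves the claim.

\paragraph{Step 3. The height function.}
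The set $\QQ=\QQ_0\cup\QQ_1$ is simply connected, and its horizontal sections are intervals. By \eqref{eq:argN} and \eqref{eq:sign}, $\Re\NN>0$ on $\QQ$. For imaginary time, the separatrix moves along the real axis from the turning point $x_0$ towards the planet. Its inverse function is
\[
u(x)=\int_{x_0}^x\frac{dx'}{i\NN(x')},
\]
and this formula defines $u$ on $\QQ$. We set $T_\pm=u(e_0\eta_\pm)$. By reality, $T_-=-\overline{T_+}$. One has
\[
\partial_{\Re x}\Im u=-\Re\NN^{-1}<0\ \text{ on }\QQ,\qquad
\partial_{\Im x}\Im u=\Im\NN^{-1}>0\ \text{ on }\QQ_1\cap\{\Im x>0\}.
\]

We claim that $\Im u>A$ on the left boundary of $\QQ$, except at $\eta_\pm$. It is enough to consider its upper half. On the rays $\arg(\eta-\eta_+)=\pm\frac{3\pi}4$, the claim follows from \eqref{eq:argN}. At $\eta=2+i\delta_1$, as $e_0,\sigma\to0$,
\[
e_0^{-3/2}(\Im u-A)\longrightarrow\int_0^{\delta_1}\Im\big(6U_0(2+it)\big)^{-1/2}dt>0 .
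\]
The two monotonicity properties extend the inequality from this point to the rest of the left boundary.

Therefore, for $\Im u(\delta_0)<\mathsf c\leq A$, the set $\{\Im u=\mathsf c\}$ is a graph over $\Im x$ which crosses $\QQ$ and has both ends on the arc $|x|=\delta_0$. Along it $\Re u$ is increasing. For $\mathsf c=A$ it contains $\eta_-$ and $\eta_+$, and so $\Re T_+>0$. All the other points of these curves are regular.

It remains to follow the horizontal lines outside $\QQ$. Since $|\NN|\geq c|x|^{-1/2}$ on $\QQ$, one has $A\to A_0$ as $e_0\to0$. On the arc $|x|=\delta_0$, $u(x)$ converges to the inverse of $\pi-\la_0$. Thus, the remaining half lines, and the lines with $0\leq\Im u\leq\Im u(\delta_0)$, stay at a positive distance from $iA_0$ and within $o(1)$ of the closed strip of $\la_0$. On them $\lh$ is a small perturbation of $\la_0$. For large $|\Re u|$ this follows from the local stable and unstable manifolds of the saddle. This proves Item 1. The last claim of Item 2 follows from $dx/du=i\NN$ and \eqref{eq:argN}.

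\paragraph{Step 4. Dependence on the energy.}
The integrals which define $T_\pm$ are analytic in $(E,z)$, as one sees by using $\xi$ as integration variable close to the endpoint. For real $(E,z)$, write $e_0\eta_\pm=x_1\pm ix_2$. The segment between these points lies in $\QQ_0$, and
\[
T_+-T_-=\int_{-x_2}^{x_2}\frac{dt}{\NN(x_1+it)},\qquad
\partial_E(T_+-T_-)=-3\int_{-x_2}^{x_2}\frac{dt}{\NN(x_1+it)^3}.
\]
The last integral is real, and it is positive by \eqref{eq:argN}. \qed

\section{The invariant annulus}\label{sec:annulus}

By \eqref{eq:P}, $\PP^{\lfloor1/h\rfloor}$ is $\OO(\e)$-close, with all its derivatives, to the time one map of the frozen system. For the latter, the saddles form a normally hyperbolic annulus of fixed points. We cut off the variation of $J$ outside a neighborhood of $\ZZ$ and apply the theory of normally hyperbolic manifolds \cite{HPS77,Fen79}. We obtain $\MM$, the local manifolds $W^{\un,\st}(\MM)$ and the projections $\pi^{\un,\st}$. For any given $r$ and small $\e$, they are of class $C^r$ and are $\OO(\e)$-close in $C^r$ to the frozen ones. The cutoff plays no role, since the circles that we construct are invariant and lie outside its support.

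These objects need not be analytic. We first show that they are negligibly close to analytic ones.

\subsection{Analytic approximation}

Let $(\vartheta,I)$ be action-angle variables for $k$. We use the thin complex domains
\[
\ZZ_\varrho=\{|\Im\vartheta|<\varrho,\ |\Im I|<\varrho\sqrt\e,\ \Re I\in I(\ZZ)\}.
\]
Let $(\fp,\fq)$ be the coordinates, linear in $(\la-\la_\st(z),\La)$, which diagonalize the saddle. Let $\pm\nu(z)$ be its eigenvalues and $r=|\fp|+|\fq|$. Then \eqref{eq:P} reads
\begin{equation}\label{eq:local}
\begin{gathered}
\bar\fp=(1-h\nu)\fp+h\OO(r^2+\e),\qquad \bar\fq=(1+h\nu)\fq+h\OO(r^2+\e),\\
\bar\vartheta=\vartheta+h\e\big(k'(I)+\OO(r+\e)\big),\qquad \bar I=I+h\e\OO(r+\e).
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:analytic}
Fix small $r_0,\varrho>0$, then a small $\gamma>0$, and let $n=\lfloor\gamma\e^{-5/2}\rfloor$. For $|\fq|<r_0$ and $z\in\ZZ_\varrho$, there is a unique orbit $X_{-n},\dots,X_0$ of $\PP$ in the box $\{|\fp|,|\fq|<2r_0\}\times\ZZ_{2\varrho}$ such that $\fp_{-n}=0$ and the $(\fq,z)$ components of $X_0$ are the given ones. It depends analytically on $(\fq,z)$ and satisfies $|I_j-I_0|\leq C\gamma\sqrt\e$. The point $X_0$ is $\OO(\e)$-close to the unstable curve of the frozen saddle.

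If $(\fq,z)$ is real, let $X$ be the point of the local manifold $W^\un(\MM)$ with these components. Then $X_j-\PP^j(X)$ is negligible for $-n/2\leq j\leq0$.
\end{lemma}

\begin{proof}
Consider an orbit in the box with these boundary conditions. Since $\Re\nu\geq c$, the first line of \eqref{eq:local} gives
\[
\max\{|\fp_j|,|\fq_j|\}\leq\tfrac32r_0,\qquad r_j\leq C(\e+r_0\ee^{-ch|j|}).
\]
The second line then gives $|I_j-I_0|\leq C(\e+n\e^3)\leq C\gamma\sqrt\e$. Hence $\Im k'(I_j)=\OO(\sqrt\e)$ and
\[
|\Im(\vartheta_j-\vartheta_0)|\leq C(\e+n\e^{5/2})\leq C\gamma .
\]
So, for small $\gamma$, the orbit stays away from the boundary of the box.

By \eqref{eq:local}, the cone $|\delta\fp|\leq|\delta\fq|+|\delta z|$ is forward invariant, both for tangent vectors and for differences of points. Outside this cone, $|\delta\fp|$ contracts by a factor $1-ch$. Since $\{\fp=0\}$ is tangent to the cone, the orbit is unique and the implicit function theorem applies. The set of data $(\fq,z)$ for which the orbit exists is thus open. It is closed by the previous bounds, and it contains real points by the intermediate value theorem. This proves existence and analyticity. The distance to the frozen unstable curve contracts by $1-ch$ at each step, up to an error $\OO(h\e)$, so it is $\OO(\e)$ at $j=0$.

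For real data, the backward orbit of $X$ also stays in the box for $n$ steps. The difference $X_j-\PP^j(X)$ is either zero or outside the cone at $j=0$, and therefore at all earlier times. So it is $\OO(\ee^{-ch(n+j)})$. Since $hn\geq c\e^{-3/2}$, this is negligible for $j\geq-n/2$.
\end{proof}

The same lemma holds for forward orbits. We will use the following standard facts.
\begin{enumerate}[label=(\alph*)]
\item If a function is negligible and its $C^{2r}$ norm is bounded by a power of $1/\e$, then its $C^r$ norm is negligible. The same holds with $\OM$ instead of negligible, for $r$ independent of $M$.
\item If an analytic function is bounded by a power of $1/\e$ on a product of complex neighborhoods of real intervals, and is negligible (or $\OM$) at real points, then it is negligible (or $\OM$) on a domain reduced by a fixed factor. This is the two constants theorem, applied in each variable.
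\item Assume that a function of one variable is bounded in $C^M$, and changes by $\OM$ between consecutive points of a mesh whose size is of order $\e$ or $\e^2$. Then it is constant up to $\OM$. This follows by Lagrange interpolation.
\end{enumerate}

\subsection{Proof of Proposition \ref{prop:circles}}

Lemma~\ref{lem:analytic} and its forward version give two analytic hypersurfaces. Their intersection is an analytic graph $(\fp,\fq)=\OO(\e)$ over $\ZZ_\varrho$, whose real part is negligibly close to $\MM$. Let $\wh F(z)$ be the $z$ component of $\PP$ on this graph. It is negligibly close to $F$ at real points, and
\[
\wh F=\mathrm{Id}+h\e\big(\nabla^\perp k+\OO(\e)\big)\qquad\text{on }\ZZ_\varrho .
\]
We now reduce $\varrho$ finitely many times. By Cauchy estimates, the restriction of $\e\Omega$ to the graph is $(1+\OO(\e^{3/2}))\,d\vartheta\wedge dI$. We replace $I$ by a primitive $\tilde I=I+\OO(\e^{3/2})$ of this density. Write $(\vartheta_1,\tilde I_1)=\wh F(\vartheta,\tilde I)$ and consider, in the variables $(\vartheta,\tilde I_1)$, the analytic form
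\[
(\tilde I-\tilde I_1)\,d\vartheta+(\vartheta_1-\vartheta)\,d\tilde I_1 .
\]
Since $F$ is exact symplectic, (a) shows that the differential and the period of this form are negligible at real points. By (b), they are negligible on $\ZZ_\varrho$. So the form differs negligibly from the differential of an analytic function. This function generates an analytic exact symplectic map $\tilde F$ which is negligibly close to $\wh F$.

We apply Neishtadt's theorem in the following form (see \cite{Nei84,BG94,KP94}, and \cite{GV24} for explicit constants). Suppose that an analytic exact symplectic map is at distance $d$ from the identity on a complex $\delta$-neighborhood of a domain, with $d/\delta$ small. Then, on this domain, it is $\OO(\ee^{-c\delta/d})$-close to the time one map of an analytic Hamiltonian vector field. This field equals the map minus the identity, up to $\OO(d^2/\delta)$.

For $\tilde F$ one has $d=\OO(\e^2)$ and $\delta=c\sqrt\e$, so the error is negligible. We denote the Hamiltonian by $h\e\KK$. On $\ZZ_\varrho$ one has $\nabla\KK=\nabla k+\OO(\e)$, and we normalize it so that $\KK=k+\OO(\e)$. Let $(\theta,B)$ be its action-angle variables. Then $\KK'=k'+\OO(\e)$ in a complex neighborhood of width $c\sqrt\e$, and so $\KK''=k''+\OO(\sqrt\e)$. This proves Item 1. By (a), the errors are negligible in any given $C^r$ norm.

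Moser's small twist theorem \cite{Mos62} concerns maps of $\mathbb T\times[-1,1]$ with the intersection property and of the form
\[
\bar\theta=\theta+\alpha+\beta(\mathsf b+p_1),\qquad \bar{\mathsf b}=\mathsf b+\beta p_2 ,\qquad 0<|\beta|\leq1 .
\]
If $p_1,p_2$ are small in $C^r$, with $r=r(M)$, there is an invariant graph, bounded in $C^M$, on which the map is conjugated to an irrational rotation. The smallness condition is independent of $\alpha$ and $\beta$.

Let $\mathsf n$ be a negligible bound for the $C^r$ norm of the error in Item 1. Given $B_0$, set $B=B_0+\mathsf n^{1/4}\mathsf b$. Then $F$ takes the above form with $\beta=h\e\KK''(B_0)\mathsf n^{1/4}$, which is nonzero by Proposition~\ref{prop:real}, and with $p_1,p_2$ negligible. The intersection property holds by exactness. We obtain a minimal circle which is negligibly close in $C^M$ to $\{B=B_0\}$. This level curve is a graph $I=\text{const}+\OO(\e)$, analytic in a fixed strip in $\vartheta$. Cauchy estimates complete the proof of Item 2. \qed

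\subsection{Proof of Proposition \ref{prop:whiskers}}

We use $(u,y)$ as coordinates on $W^\diamond(\MM)$ and $z$ as coordinate on $\MM$.

\paragraph{Item 1.}
This is the Melnikov computation for slow variables (see \cite{Rob83}). Let $\delta z=z\circ\PP-z$. For $X\in W^\un(\MM)$,
\[
z(X)-z(\pi^\un X)=\sum_{j<0}\big(\delta z(\PP^jX)-\delta z(\PP^j\pi^\un X)\big).
\]
By \eqref{eq:P}, the $j$-th term equals $h\e\nabla^\perp(V-k)$ evaluated at $(\lh(u+jh),y)$, up to an error $\OO(h\e^2\ee^{-ch|j|})$. The same holds for its derivatives, and there is an analogous formula for $\pi^\st$. Since $z=y+\e\int_0^u\nabla^\perp V+\OO(\e^2)$, we obtain, in any given $C^r$ norm,
\begin{equation}\label{eq:proj}
\pi^\diamond(u,y)=y+\e\big(Z^\diamond(y)+u\nabla^\perp k(y)\big)+\OO(\e^2),
\end{equation}
where
\[
Z^\un=-\int_{-\infty}^0\nabla^\perp(V-k)\,du,\qquad Z^\st=\int_0^\infty\nabla^\perp(V-k)\,du .
\]
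By \eqref{eq:gradA}, $Z^\st-Z^\un=\nabla^\perp\AAA$.

The condition $\pi^\diamond(u,y)\in\CC$ determines $y_2$ as a function of $(u,y_1)$, bounded in $C^M$. By invariance and \eqref{eq:flowbox}, it is $h$-periodic in $u$ up to $\OM$. By (c), it equals $Y^\diamond(y_1)+\OM$, where $Y^\diamond$ is its value at $u=0$. Formula \eqref{eq:proj} gives $Y^\diamond=Y+\OO(\e)$ and
\[
Y^\un-Y^\st=-\e(\partial_g\AAA+Y'\partial_J\AAA)+\OO(\e^2)=\e S'+\OO(\e^2).
\]

Each iterate changes $\wh H$ by $\OM$. After $\e^{-2}$ iterates, a point is exponentially close to the orbit of its projection. Therefore,
\begin{equation}\label{eq:Eproj}
E=\wh H\circ\pi^\diamond+\OM\qquad\text{on }W^\diamond(\MM).
\end{equation}
By (c), $\wh H=E_0+\OM$ on $\CC$. This proves Item 1.

\paragraph{Item 2.}
For large $R$, the points with $u$ in the $1$-neighborhood of $\DD^\un$ and $|y-z_0|\leq c\sqrt\e$ lie in the domain of Lemma~\ref{lem:analytic}. We choose $\varrho$ there so that $\KK$ is analytic on $\ZZ_{2\varrho}$. Consider the two analytic equations
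\[
\fp=\fp_0(\fq,z),\qquad \KK\big(z_{-\lfloor n/2\rfloor}(\fq,z)\big)=\KK_\CC .
\]
The points of $W^\un(\CC)$ satisfy them up to negligible errors. In flow box coordinates they are equivalent to
\[
E=k(y)+\OO(\e),\qquad k(y)=k(z_0)+\OO(\gamma\sqrt\e).
\]
For small $\gamma$, Rouch\'e's theorem gives a unique and simple solution $(\wh E^\un,\wh Y^\un)$. It is bounded and analytic for $|y_1-g_0|\leq c'\sqrt\e$, and it is negligibly close to $W^\un(\CC)$ at real points. The stable case is identical.

By Item 1 and (b), $\wh E^\diamond=E_0+\OM$ and $\wh Y^\diamond$ is independent of $u$ up to $\OM$. By (a), its first five derivatives in $y_1$ at $g_\e$ are those of $Y^\diamond$, up to $\OM$. By Cauchy estimates, its Taylor remainder of order six is $\OO(\e^3)$ for $|y_1-g_\e|\leq\e$. Hence,
\[
\wh Y^\diamond=Y^\un(g_\e)+\e(Y^\diamond)'(g_\e)s+\tfrac12\e^2Y''(g_0)s^2+\OO(\e^3),
\]
which implies the stated formulas.

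\paragraph{Item 3.}
Write $W^\diamond(\MM)=\{E=k^\diamond(u,y)\}$. By invariance, (c) and (a), $\partial_uk^\diamond=\OM$. By \eqref{eq:proj} and \eqref{eq:Eproj}, in the $C^1$ norm,
\[
k^\un=k+\OO(\e),\qquad \e^{-1}(k^\st-k^\un)=\nabla k\cdot\nabla^\perp\AAA+\OO(\e).
\]
On the curve $J=Y(g)$ one has $\nabla k\cdot\nabla^\perp\AAA=\partial_Jk\,S'$, which has a simple zero at $g_0$. So $W^\un(\MM)$ and $W^\st(\MM)$ intersect transversally along a surface $y=y(u,E)$. It satisfies $\partial_uy=\OM$ and $\nabla k\cdot\partial_Ey=1+\OO(\e)$. On this surface, by \eqref{eq:proj},
\[
\partial_u\pi^\diamond=\e\nabla^\perp k+\OO(\e^2),\qquad\partial_E\pi^\diamond=\partial_Ey+\OO(\e).
\]
Thus, both projections are local diffeomorphisms on it. In particular, the stable fibers are not tangent to the surface, and therefore they are transverse to $W^\un(\MM)$. The direction of $\CC$ is $\nabla^\perp k+\OO(\e)$. So the preimage of $\CC$ by $\pi^\un$ is a curve $E=E(u)$ with $E'(u)=\OO(\e^2)$. This is the curve $X(u)$. \qed

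\section{Analysis close to a complex collision}\label{sec:passage}

In this section we prove Theorem~\ref{thm:passage}. We first follow orbits which pass at a distance of order $h$ from the singularity. For them the energy has a jump of order one, which we compute. Then we extract the first Fourier harmonic of the jump.

\subsection{One iterate of the map}

Let $\Phi^t$ be the flow of $f(L)$. We write $\PP=\Phi^\pi\circ\mathcal T\circ\Phi^\pi$, and we denote by $X_W$ the Hamiltonian vector field of $W$ in the unscaled variables $(\la,L,z)$.

\begin{lemma}\label{lem:kick}
In the sector of Theorem~\ref{thm:sing}, if $|\xi|/\e$ is large enough,
\[
\mathcal T=\mathrm{Id}+2\pi\mu X_W+\OO(\mu^2|\xi|^{-3}).
\]
\end{lemma}

\begin{proof}
The map $\mathcal T$ is the flow of the Hamiltonian $(K-f)\circ\Phi^\phi$ along the path of \eqref{eq:path}. The function $D$ is Lipschitz. Hence, on a ball of radius $c|D|$ around a point of the path, $H_1=\OO(|D|^{-1/2})$. Since $\mu|D|^{-3/2}=\OO(\sqrt\e)$, equation \eqref{def:K} can be solved there, and
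\[
K-f=\mu H_1|_{\Gamma=\Gamma_0-f}+\OO(\mu^2|D|^{-2}).
\]
By Cauchy estimates, the vector field is $\OO(\mu|D|^{-3/2})$ and its derivative is $\OO(\mu|D|^{-5/2})$. The contribution of the remainder to the vector field is $\OO(\mu^2|D|^{-3})$.

By \eqref{eq:path}, the total displacement is $\OO(\mu/|\xi|)$. This is much smaller than $|\xi|$, so the solution stays in these balls. The first Picard iterate is $\mathrm{Id}+2\pi\mu X_W+\OO(\mu^2|\xi|^{-5/2})$. It differs from $\mathcal T$ by $\OO(\mu|\xi|^{-2}\cdot\mu|\xi|^{-1})$.
\end{proof}

The singular part of $X_W$ is $(\fa/\xi)X_\xi$. Along the flow of $X_\xi$, $L$ grows with unit speed. Let $\zeta(L,z)$ be the value of $z$ when this flow reaches $L=1$. We use the coordinates $(\xi,v,\zeta)$, with $v=3\La$, in which the singular part only moves $v$. We write $V(\xi,\zeta)=W|_{L=1}$ and define
\[
\EE=V(\xi,\zeta)-\frac{v^2}6,\qquad
\tau=\int_0^\xi\frac{d\xi'}{i\sqrt{6(\EE-V(\xi',\zeta))}},\qquad
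\fl=\log\frac1{|\xi|},\qquad N=\frac{|\tau|}h .
\]
The frozen flow $\dot\xi=v$, $\dot v=3\partial_\xi V$ preserves $(\EE,\zeta)$ and satisfies $\dot\tau=1$. Since $V=\fa\log\xi+\fr$, for bounded $\EE$ and small $\xi$ one has
\begin{equation}\label{eq:tau}
|v|\asymp\sqrt\fl,\qquad\tau=\frac\xi v\big(1+\OO(\fl^{-1})\big),\qquad\partial_\EE\tau=\OO(|\tau|/\fl),\qquad\partial_\zeta\tau=\OO(|\tau|).
\end{equation}
In particular $|\xi|\asymp Nh\sqrt\fl$. Since $\arg v$ is close to $\frac\pi2$, the points with $\Im\tau\leq0$ lie well inside the sector. Lemma~\ref{lem:kick} applies to them if $N$ is large.

The map $\Phi^\pi$ adds $\frac h2v+\OO(\e^2\fl)$ to $\xi$ and fixes $(v,\zeta)$. By Lemma~\ref{lem:kick}, $\mathcal T$ changes $(\xi,\zeta)$ by $\OO(\e^2\fl+\e^4|\xi|^{-3})$ and adds to $v$ the quantity
\begin{equation}\label{eq:kickv}
3h\,\partial_\xi V+\OO\big(\e^2\sqrt\fl\,|\xi|^{-1}+\e^3|\xi|^{-3}\big).
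\end{equation}
Up to these errors, $\PP$ is a step of the leapfrog scheme for the frozen flow. Rescale $\xi$ and $v$ by their initial values. Then the step has size $\OO(1/N)$ and the force is $\OO(1/\fl)$. The scheme has order two, so its relative error is $\OO(\fl^{-1}N^{-3})$.

Altogether, $\PP$ differs from the time $h$ frozen flow by a relative error $\OO(\fl^{-1}N^{-3}+\e\sqrt\fl/N)$ in $\xi$ and $v$. By \eqref{eq:tau},
\begin{equation}\label{eq:step}
\begin{aligned}
\bar\EE-\EE&=\OO\big(N^{-3}+\e\,\fl^{3/2}N^{-1}\big),\\
\bar\zeta-\zeta&=\OO\big(\e N^{-3}+\e^2\fl\big),\\
\bar\tau-\tau&=h+h\,\OO\big(\fl^{-1}N^{-2}+\e\sqrt\fl\big).
\end{aligned}
\end{equation}

\subsection{The jump of the energy}

At a distance of order $\rho$ from the singularity both systems of coordinates are defined. They are related by
\begin{equation}\label{eq:match}
\tau=u-T(E,y)+\e\Psi,\qquad(\EE,\zeta)=(E,y)+\OO(\e),
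\end{equation}
where $\Psi$ is analytic and bounded. The bounds in \eqref{eq:match} depend on $\rho$, whereas those in \eqref{eq:step} do not. Given $\rho$ and $\BB$, we fix a large $\kappa$ and consider the initial conditions with $(E,y)\in\frac34\BB$ and
\begin{equation}\label{eq:entry}
|\Re(u-T)+\rho|\leq4h,\qquad-\rho-h\leq\Im(u-T)\leq-(\kappa-1)h .
\end{equation}

\begin{lemma}\label{lem:jump}
On \eqref{eq:entry}, the function $\Delta=\PP^n-\mathrm{Id}-(nh,0,0)$ is analytic. Its components satisfy $\Delta_u,\Delta_E=\OO(1)$ and $\Delta_y=\OO(\e)$. For $\Im(u-T)=-\kappa h$, as $\e\to0$,
\[
\Delta_E=2\pi i\,\fa\,\frac{\tilde w}{1+\tilde w}+o(1),\qquad \tilde w=w\,\ee^{-i\Psi}\big(1+\OO(\sqrt\rho)+o(1)\big).
\]
Here $\fa$ is evaluated at $\xi=0$, $L=1$, $z=y$, and the constant in $\OO(\sqrt\rho)$ is independent of $\rho$ and $\kappa$.
\end{lemma}

\begin{proof}
We prove by induction that $|\tau_j-\tau_0-jh|\leq h$ and that $(\EE_j,\zeta_j)$ stays in $\BB$. Let $j_0$ minimize $|\Re\tau_0+jh|$. As long as these bounds hold, $\Im\tau_j\leq-\kappa h/2$ and $N_j\geq c(\kappa+|j-j_0|)$. One has $\fl\leq C|\log\e|$ always, and $\fl\geq c|\log\e|$ when $N\leq\e^{-1/2}$. Moreover,
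\[
\sum_j\e\sqrt{\fl_j}\leq C\int_0^{2\rho}\sqrt{|\log t|}\,dt\leq C\sqrt\rho .
\]
Adding up \eqref{eq:step}, we obtain
\begin{equation}\label{eq:sum}
\EE_j-\EE_0=\OO(\kappa^{-2})+o(1),\quad\zeta_j-\zeta_0=\OO(\e),\quad\tau_j=\tau_0+jh+h\big(\OO(\sqrt\rho)+o(1)\big).
\end{equation}
This closes the induction. Together with \eqref{eq:match}, it gives the bounds on $\Delta$.

Assume now that $\Im(u-T)=-\kappa h$. Then $t=\tau_{j_0}/h$ is bounded. Fix a large integer $m$. By \eqref{eq:step}, the steps outside the window $-m\leq j-j_0<m$ change $\EE$ by $\OO(m^{-2})+o(1)$.

Inside the window, $\fl\to\infty$. So $v$ is constant up to a factor $1+o(1)$, and
\[
\xi_{j_0+j}=vh(t+j)(1+o(1)).
\]
In the corresponding step, $\mathcal T$ is applied at $\xi=vh(t+j+\frac12)(1+o(1))$. By \eqref{eq:kickv}, it changes $-v^2/6$ by $-\fa/(t+j+\frac12)+o(1)$. The total change of $V$ along the window is $\fa\log\frac{t+m}{t-m}+o(1)$, where the logarithm is continued through the lower half plane. Hence the change of $\EE$ along the window is, up to $o(1)$,
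\[
\fa\bigg(\log\frac{t+m}{t-m}-\sum_{j=-m}^{m-1}\frac1{t+j+\frac12}\bigg)\xrightarrow[m\to\infty]{}\pi\fa\,(i+\tan\pi t)=2\pi i\,\fa\,\frac{\tilde w}{1+\tilde w},
\]
with $\tilde w=\ee^{-2\pi it}$. The formula for $\tilde w$ follows from \eqref{eq:match} and \eqref{eq:sum}.
\end{proof}

\subsection{End of the proof of Theorem \ref{thm:passage}}

\begin{lemma}\label{lem:fourier}
Let $\varphi$ be analytic on $\{|\Re t|\leq2,\ -l\leq\Im t\leq0\}$, with $|\varphi|\leq\beta_0$. Assume that $|\varphi(t+1)-\varphi(t)|\leq\beta_1$ whenever both terms are defined, and that $|\varphi|\leq\beta_1$ on the lower side. Then, for $|\Re t|\leq\frac12$ and $1-l\leq\Im t\leq-1$,
\[
\varphi(t)=\ee^{-2\pi it}\int_0^1\varphi(t')\ee^{2\pi it'}dt'+\OO\big(\beta_0|\ee^{-2\pi it}|^2+l\beta_1\big).
\]
\end{lemma}

\begin{proof}
The value $\varphi(t)$ is the integral of $\varphi(t')/(1-\ee^{-2\pi i(t'-t)})$ over the boundary of the subrectangle $|\Re(t'-t)|\leq\frac12$. The vertical sides cancel up to $\OO(l\beta_1)$, and the lower side contributes $\OO(\beta_1)$. On the upper side, the kernel is $-\ee^{2\pi i(t'-t)}+\OO(|\ee^{-2\pi it}|^2)$.
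\end{proof}

By Cauchy estimates, $\Delta$ has Lipschitz constant $\OO(1/\e)$. Since $\PP^n$ commutes with $\PP$, \eqref{eq:flowbox} implies that $\Delta$ is $h$-periodic in $u$ up to $\OM$. If $\Im(u-T)\leq-\frac34\rho$, the whole orbit lies in the flow box, so that $\Delta=\OM$ and the theorem holds trivially.

For the remaining points we apply Lemma~\ref{lem:fourier} to each component of $\Delta$, with $t=(u-T+\rho)/h+i\kappa$. We obtain
\begin{equation}\label{eq:harm}
\Delta=w\,(b_u,b,b_y)+\big(\OO(|w|^2),\OO(|w|^2),\OO(\e|w|^2)\big)+\OM ,
\end{equation}
with coefficients which are analytic and bounded in $(E,y)$. The coefficient $b$ is the average of $\Delta_E/w$ over a segment of length $h$ in $\Im(u-T)=-\kappa h$. On this segment $\Psi$ is constant up to $\OO(\e)$. By Lemma~\ref{lem:jump},
\[
b=2\pi i\,\fa\,\ee^{-i\Psi}\big(1+\OO(\sqrt\rho+\ee^{-\pi\kappa})\big)+o(1).
\]
Therefore $C^{-1}\leq|b|\leq C$, if $\rho$ is small and $\kappa$ is large.

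The other coefficients are determined by the symplectic character of $\mathrm{Id}+\Delta$. At the points where $|w|=\e^{10}$, \eqref{eq:harm} and Cauchy estimates show that the $1$-form
\[
w\,\Big(b_u\,dE-b\,du+\e^{-1}(b_{y_1}dy_2-b_{y_2}dy_1)\Big)
\]
is closed up to $\OO(\e^7|w|)$. We now use that $dw=-i\e^{-1}w\,(du-dT)$, and that the derivatives of $b$ are bounded on $\frac12\BB$. The coefficients of $du\wedge dE$ and $du\wedge dy_j$ give
\[
b_u=b\,\partial_ET+\OO(\e),\qquad b_y=\e\,b\,\nabla^\perp T+\OO(\e^2).
\]
For $|w|\leq\e$, \eqref{eq:harm} is then the statement of the theorem. \qed

\section{Splitting of the whiskers}\label{sec:splitting}

In this section we prove Theorem~\ref{thm:chain}. Fix $\CC\in\mathfrak C$, let $X(u)$ be the curve of Proposition~\ref{prop:whiskers}, and define
\[
\mathfrak d(u)=\KK(\pi^\st X(u))-\KK_\CC .
\]
This is the change of $\KK$ along the homoclinic orbit to $\MM$ through $X(u)$. Since $\KK\circ F-\KK$ is negligible, $\mathfrak d$ takes the same values on every fundamental arc of the curve, up to negligible errors.

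\subsection{A lower bound}

\begin{proposition}\label{prop:lower}
One has $\max|\mathfrak d|\geq\ee^{-C/\e}$.
\end{proposition}

\begin{proof}
\emph{Step 1. The two jumps.}
Let $T_\pm^0=T_\pm(E_0,g_\e,Y^\un(g_\e))$. The arguments are real, so $\Im T_+^0=\Im T_-^0$. We define
\[
\omega=\e^{-1}\ee^{-i(u-T_-^0)/\e},\qquad d_\pm=(\partial_g+Y'(g_0)\partial_J)T_\pm,\qquad d_0=\partial_E(T_+-T_-),
\]
where the derivatives are evaluated at $(k(z_0),z_0)$. By Theorem~\ref{thm:sing} and Proposition~\ref{prop:real},
\begin{equation}\label{eq:signs}
d:=d_+-d_-\in\mathbb R,\qquad d_0<0,\qquad S'':=S''(g_0)>0 .
\end{equation}
Fix a small $\omega_0>0$, and let $A_\e=A+o(1)$ be the value of $\Im u$ at which $|\omega|=\omega_0$. Consider the rectangle
\[
\mathcal R=\{|\Re u+R|\leq1,\ 0\leq\Im u\leq A_\e\}.
\]
For $u\in\mathcal R$ and $|s|\leq\frac12$, we iterate $\lfloor2R/h\rfloor$ times the point $(u,\wh E^\un,g_\e+\e s,\wh Y^\un)$. Its orbit passes below $T_-$ and then below $T_+$. For the rest of the time it obeys \eqref{eq:flowbox}.

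At the initial point, $T_-=T_-^0+\e d_-s+\OO(\e^2)$. By Theorem~\ref{thm:passage}, the first passage produces the jump
\[
\big(\e\chi_-\partial_ET_-+\OO(\e^2),\ \e\chi_-+\OO(\e^2),\ \e^2\chi_-\nabla^\perp T_-+\OO(\e^3)\big),\qquad \chi_-=b_-\,\omega\,\ee^{id_-s}.
\]
This jump changes $u-T_+(E,y)$ by $-\e d_0\chi_-+\OO(\e^2)$. So the second passage produces a jump of the same form, with $T_+$ in place of $T_-$ and with
\[
\chi_+=b_+\,\omega\,\ee^{id_+s+id_0\chi_-}.
\]
The numbers $b_\pm$ depend on $\e$ but not on $(u,s)$, and $C^{-1}\leq|b_\pm|\leq C$. We have included in $b_+$ the factor $\ee^{i(T_+^0-T_-^0)/\e}$, which has modulus one. The condition $|w|\leq\e$ holds at both passages if $\omega_0$ is small.

Let $(\bar u,\bar E,\bar y)$ be the final point and write $\bar y_1=g_\e+\e\bar s$. We measure its distance to the stable whisker by
\[
\GG_1=\e^{-2}\big(\bar y_2-\wh Y^\st(\bar u,\bar s)\big),\qquad\GG_2=\e^{-1}\big(\bar E-\wh E^\st(\bar u,\bar s)\big).
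\]
These functions are analytic in $(u,s)$. By Proposition~\ref{prop:whiskers}, and in particular \eqref{eq:diffY},
\begin{equation}\label{eq:G}
\GG_1=S''s-d_-\chi_--d_+\chi_++\OO(\e),\qquad\GG_2=\chi_-+\chi_++\OO(\e).
\end{equation}
For small $\omega_0$, Rouch\'e's theorem gives a unique solution $s=s(u)$ of $\GG_1=0$. The function $\mathfrak g(u)=\GG_2(u,s(u))$ is analytic on $\mathcal R$, and $|\mathfrak g|\leq C$.

\medskip
\emph{Step 2. The jumps do not cancel.}
Remove the terms $\OO(\e)$ from \eqref{eq:G}. The first equation then has an analytic solution $s_0(\omega)$ for $|\omega|\leq\omega_0$, with $s_0(0)=0$. Let $\mathfrak g_0(\omega)$ be the value of $\chi_-+\chi_+$ on it, so that $\mathfrak g=\mathfrak g_0+\OO(\e)$.

Assume that $\mathfrak g_0\equiv0$. Then $\chi_+=-\chi_-$, and the first equation gives $S''s_0=-d\chi_-$. Moreover,
\[
-1=\frac{\chi_+}{\chi_-}=\frac{b_+}{b_-}\exp\big(i(ds_0+d_0\chi_-)\big).
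\]
So $ds_0+d_0\chi_-$ is constant, and it vanishes at $\omega=0$. Therefore,
\[
\Big(d_0-\frac{d^2}{S''}\Big)\chi_-\equiv0 .
\]
This is impossible, since the first factor is negative by \eqref{eq:signs} and $\chi_-\neq0$ for $\omega\neq0$.

The parameters $b_\pm$ and $z_0$ vary in compact sets. Hence $\max_{|\omega|=\omega_0/2}|\mathfrak g_0|$ is bounded below by a positive constant. We conclude that there is a point $u_1$ such that
\[
|\Re u_1+R|\leq h,\qquad\Im u_1=A_\e-\e\log2,\qquad|\mathfrak g(u_1)|\geq c .
\]

\medskip
\emph{Step 3. Back to the real line.}
The harmonic measure of the lower side of $\mathcal R$ is bounded below by the harmonic function
\[
\cos\big(\tfrac\pi2(\Re u+R)\big)\,\frac{\sinh\big(\frac\pi2(A_\e-\Im u)\big)}{\sinh(\frac\pi2A_\e)} .
\]
At $u_1$ it is thus at least $c\e$. Let $\mathfrak m$ be the maximum of $|\mathfrak g|$ on the lower side. The two constants theorem gives $c\leq C(\mathfrak m/C)^{c\e}$, that is,
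\begin{equation}\label{eq:mlower}
\mathfrak m\geq\ee^{-C/\e}.
\end{equation}

It remains to compare $\mathfrak m$ with $\max|\mathfrak d|$. We may assume that $\max|\mathfrak d|\leq\e^5$, and we omit negligible terms. Let $u\in\mathcal R$ be real. The point $X(u)$ lies in $W^\un(\CC)$, and its iterates in the flow box are at distance $\OO(\max|\mathfrak d|)$ from $W^\st(\CC)$. By Item 1 of Proposition~\ref{prop:whiskers}, its coordinate $s$ is $\OO(\e^3)$. By Item 2, both $\GG_1$ and $\GG_2$ are $\OO(\e^{-2}\max|\mathfrak d|)$ at $(u,s)$. Since $\partial_s\GG_1$ is close to $S''$, the same bound holds for $s-s(u)$, and hence for $\mathfrak g(u)$. Thus $\mathfrak m\leq C\e^{-2}\max|\mathfrak d|$, up to a negligible term, and \eqref{eq:mlower} completes the proof.
\end{proof}

\subsection{End of the proof of Theorem \ref{thm:chain}}

We show that $\mathfrak d$ takes both signs. The argument is a form of the exactness of the scattering map \cite{DLS08}.

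Let $\alpha$ be a primitive of $\e\Omega$, and write $\PP^*\alpha-\alpha=d\Pi$. For an arc $\beta$ from a point $X$ to $\PP(X)$, define its flux as
\[
\mathrm{Fl}(\beta)=\int_\beta\alpha-\Pi(X).
\]
Then $\mathrm{Fl}(\PP\beta)=\mathrm{Fl}(\beta)$. Let $\beta$ be a fundamental arc of the curve $X(u)$. The arcs $\PP^j\beta$ and $\PP^j\pi^\st\beta$ approach each other exponentially as $j\to\infty$, at a faster rate than their lengths grow. Hence $\mathrm{Fl}(\beta)=\mathrm{Fl}(\pi^\st\beta)$. Likewise, $\mathrm{Fl}(\beta)=\mathrm{Fl}(\pi^\un\beta)$.

We evaluate these fluxes in the coordinates of Proposition~\ref{prop:circles}, translated so that $\KK(0)=\KK_\CC$. The flux does not depend on the primitive, up to an additive constant. The arc $\pi^\un\beta$ lies in $\CC$, and $F^*(B\,d\theta)-B\,d\theta=h\e B\KK''(B)\,dB$ up to a negligible error. Therefore, again up to a negligible error,
\begin{equation}\label{eq:flux}
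\int_{\pi^\st\beta}B\,d\theta=\OO(\e^2B_1^2),
\end{equation}
where $B_1$ is the value of $B$ at the initial point of $\pi^\st\beta$.

By Item 3 of Proposition~\ref{prop:whiskers}, $\theta$ is monotone along this arc and its total variation is of order $\e^2$. Moreover $B=\OO(\e)$, and $dB/du$ is bounded. We choose the initial point of $\beta$ so that $|B_1|$ is minimal. If $B$ vanishes somewhere, then $B_1=0$. Otherwise $B$ has constant sign, and \eqref{eq:flux} gives $|B_1|\leq CB_1^2$ up to a negligible error, so that $B_1$ is negligible. In both cases, the integral in \eqref{eq:flux} is negligible.

On the other hand, $|B|\asymp|\mathfrak d|$. By Proposition~\ref{prop:lower} and the bound on $dB/du$, one has $\int|B|\,|d\theta|\geq\ee^{-C/\e}$ for a larger $C$. So the positive and the negative parts of $B$ both have integrals of at least this order. Consequently, there exists $C_1$ such that $\mathfrak d$ takes values larger than $2\ee^{-C_1/\e}$ and values smaller than $-2\ee^{-C_1/\e}$.

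Let $\CC'\in\mathfrak C$ satisfy $|\KK_{\CC'}-\KK_\CC|\leq\ee^{-C_1/\e}$. The connected arc $\pi^\st\beta$ has points on both sides of $\CC'$, and so it meets $\CC'$. The corresponding point $X(u)$ belongs to $W^\un(\CC)\cap W^\st(\CC')$. The transversality is given by Item 3 of Proposition~\ref{prop:whiskers}. \qed

\end{document}
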